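\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Coalescing Complex Singularities of Steep Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grant conjectured in 1973 that the corner of the highest water wave is formed by the coalescence of several square-root singularities. We prove this conjecture in a strong form, for Stokes waves of any depth and for solitary waves. For every $N$, each sufficiently steep wave has $N$ square-root branch points at distinct positions, on higher Riemann sheets, which collapse to the crest like the cube of the crest speed. They lie close to a logarithmic spiral, with the universal ratio
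$$\exp\frac{2\pi(\mu+i)}{1+\mu^2},\qquad \mu\tanh\frac{\pi\mu}{2}=\frac1{\sqrt3}.$$
We also show that every Stokes wave on deep water, whatever its height, has infinitely many distinct branch points per period.
\end{abstract}

\section{Introduction}

A steady gravity wave without a stagnation point has an analytic free surface, and all its singularities are complex. The nearest one is well understood. What is known about the others rests mostly on formal and numerical work. The purpose of this paper is to locate infinite arrays of these singularities rigorously and to follow them as the highest wave is approached.

We work in the frame of the wave, with gravity equal to $1$. Let $z$ be the complex position, measured from the point at the stagnation level above a crest, and let $\phi+i\psi$ be the complex potential, vanishing at that crest. Put
$$s=i(\phi+i\psi),\qquad F(s)=iz,\qquad p=F'.$$
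The free surface is then the imaginary axis, the line below the crest is the positive real axis, and $1/p$ is the complex velocity.

\begin{Definition}
Let $Q,L\in(0,\infty]$, not both infinite. A \emph{wave} is a function $F$, holomorphic near the strip $0\le\Re s\le Q$ and real on the real axis, such that $p$ and $1/p$ are bounded in the strip, $\Re p>0$ there, and
\begin{equation}\label{bern}
2|p|^2\Re F=1\ \text{ on }\Re s=0,\qquad \Im p(iX)<0\ \text{ for }0<X<L .
\end{equation}
If $Q<\infty$ we require $p$ to be real on $\Re s=Q$. If $L<\infty$ we require $p$ to have period $2iL$.
\end{Definition}

These are the usual symmetric, monotone Stokes waves ($L<\infty$) and solitary waves ($L=\infty$). The crest speed is $q=1/p(0)$, and closeness to the highest wave is measured by
$$\varepsilon=q^3/\min(Q,L).$$
Families with $\varepsilon\to0$ exist in deep water, in finite depth and in the solitary case \cite{KN,AT1,AT2}. By symmetry, Bernoulli's condition in (\ref{bern}) can be written as
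\begin{equation}\label{main}
F'(s)\,F'(-s)\,\big(F(s)+F(-s)\big)=1,
\end{equation}
and this equation governs the analytic continuation of $F$.

The highest wave has a $120^\circ$ corner, where $F\sim(3s/2)^{2/3}$ \cite{AFT}. Grant \cite{Grant} observed that for any lower wave, (\ref{main}) allows only singularities of square-root type. He conjectured that several of them must coalesce to produce the exponent $2/3$. On the first sheet, however, only one singularity per period is found, at a point $s=-v$ above the crest; see Tanveer \cite{Tan} and Plotnikov and Toland \cite{PT}. Tanveer also predicted a mirror point at $s=v$ on the next sheet.

Lushnikov \cite{Lush} found, in deep water, an infinite chain of sheets branched over these two points. He conjectured a nested radical form for steep waves, which implies further branch points off the real and imaginary axes. Crew and Trinh \cite{CrT} computed such points, and concluded from their computations that there are infinitely many distinct ones, coalescing at the crest. Numerical work in finite depth was begun in \cite{BDS}. We are not aware of a proof that even one of these further points exists.

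Let $\mu=0.7143\ldots$ be the positive root of $\mu\tanh(\pi\mu/2)=1/\sqrt3$, and set
\begin{equation}\label{const}
\lambda=-1-i\mu,\qquad P=-\frac{2\pi i}{\lambda}=\frac{2\pi(\mu+i)}{1+\mu^2}.
\end{equation}
We say that $s_*$ is a \emph{square-root branch point} if the branch of $F$ in question is a convergent series in $(s-s_*)^{1/2}$ in which the coefficient of $(s-s_*)^{1/2}$ is not zero.

\begin{Theorem}\label{T1}
For every $N\in\mathbb N$ and $\eta>0$ there are $\varepsilon_0,R>0$ such that every wave with $\varepsilon<\varepsilon_0$ has points $s_j=e^{\zeta_j}$, $j=1,\dots,N$, with the following properties.
\begin{enumerate}
\item[(a)] Starting from the point $|s_j|$ in the fluid, $F$ continues counterclockwise along the circle $|s|=|s_j|$ through the angle $\Im\zeta_j$, and there has a square-root branch point at $s_j$.
\item[(b)] $|s_j|\le Rq^3$, $|F(s_j)|\le Rq^2$ and $0<\Im\zeta_j\le R$.
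\item[(c)] $|\zeta_{j+1}-\zeta_j-P|<\eta$ for $j<N$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
We have $e^{\Re P}\approx19.5$ and $\Im P\approx4.16$, or about $238^\circ$. For $\eta\le1/20$ the $s_j$ are therefore distinct, and of any two consecutive ones at least one makes an angle of $1/4$ or more with both axes. By (b), the points and the paths leading to them shrink to the crest as $q\to0$. This proves Grant's conjecture in the form proposed by Crew and Trinh, at every depth.
\end{Remark}

In deep water no steepness is needed to obtain infinitely many singularities.

\begin{Theorem}\label{T2}
Let $Q=\infty$, and let $c=\lim_{s\to+\infty}1/p(s)$ be the wave speed. The continuation of $F$ has square-root branch points $t_k$, for all large integers $k$, with
$$t_k=2Lk+c^3(1+2i)\log k+O(1),\qquad t_{k+1}-t_k\to2L .$$
In particular, infinitely many $t_k$ are distinct modulo the period $2iL$, and the numbers $\Im t_k$ are dense modulo $2L$.
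\end{Theorem}

\begin{Remark}
We do not claim to have found all the singularities, and we do not address the nested radical formula of \cite{Lush} itself.
\end{Remark}

The proof of Theorem \ref{T1} has four steps.
\begin{enumerate}
\item[(i)] On the scale $q^3$, steep waves converge along subsequences to solutions in a half-plane, which we call crest solutions (\S2).
\item[(ii)] A crest solution differs from the corner flow, for large $s$, by a relative correction $as^\lambda+\bar as^{\bar\lambda}$. An integral identity shows that $a\neq0$ (\S3, \S4).
\item[(iii)] The term $\xi=s^\lambda$ decays along rays but grows with $\arg s$. Where it is no longer negligible, the solution is given to leading order by a function of $\xi$ alone (\S5).
\item[(iv)] By Picard's theorem this function has a singularity. The singularity is a stable square-root branch point, so it passes to the exact solution (\S5).
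\end{enumerate}

The scaling in (i) and the exponents in (ii) were found by Longuet-Higgins and Fox \cite{LF}, and the scaled problem was studied rigorously by McLeod \cite{McL}. Step (iii) is a form of transasymptotic matching, developed for ODEs by O.~Costin and R.~D.~Costin \cite{CC}. The transfer of singularities from a leading order equation to the solution of a PDE was carried out by O.~Costin and Tanveer \cite{CT}. Those results do not cover equations with a complex shift, such as (\ref{shift}) below, and we prove what is needed directly.

With $f(\zeta)=F(e^\zeta)$, equation (\ref{main}) becomes
\begin{equation}\label{shift}
f'(\zeta)\,f'(\zeta-i\pi)\,\big(f(\zeta)+f(\zeta-i\pi)\big)=-e^{2\zeta}.
\end{equation}
Theorem \ref{T1} is a consequence of the following lemma, which is proved at the end of \S5.

\begin{Lemma}\label{key}
For every crest solution there is $\zeta_*$ such that $f$ has square-root branch points
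$$\zeta_n=\zeta_*+nP+o(1),\qquad n\to\infty .$$
Each is reached from the real axis along a vertical segment, on which $f(\zeta)+f(\zeta-i\pi)\to0$ as $\zeta\to\zeta_n$.
\end{Lemma}

\section{The scaled problem near the crest}

On the surface write $p(iX)=e^{-\tau(X)-i\Theta(X)}$. Equation (\ref{main}) is invariant under $F(s)\mapsto q^{-2}F(q^3s)$, so we may assume $q=1$ and $\min(Q,L)=1/\varepsilon$. Then $F(0)=1/2$, and differentiation of (\ref{bern}) gives
\begin{equation}\label{tau}
\tau'=e^{-3\tau}\sin\Theta,\qquad e^{3\tau(X)}=1+3\int_0^X\sin\Theta .
\end{equation}

\begin{Definition}
A \emph{crest solution} is a solution $F$ of (\ref{main}) which is holomorphic near the half-plane $\Re s\ge0$ and real on the real axis, and which satisfies $p(0)=1$, $-\pi/2\le\arg p\le0$ in the first quadrant, and
\begin{equation}\label{bounds}
|p(s)|^{-3}\le4|1+s|\quad(\Re s\ge0),\qquad e^{3\tau(X)}\ge X/5\quad(X>0).
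\end{equation}
\end{Definition}

\begin{Proposition}\label{compact}
Every sequence of waves with $q=1$ and $\varepsilon\to0$ has a subsequence converging to a crest solution, locally uniformly in a neighborhood of $\Re s\ge0$.
\end{Proposition}

\begin{proof}
Write $s=s_1+is_2$. The bounded harmonic function $\Im p$ is nonpositive on the boundary of $(0,Q)\times(0,L)$. Hence $\Theta=-\arg p$ lies in $[0,\pi/2)$ inside. Since $\tau$ is even and increases on $(0,L)$, we have $1\le e^{3\tau}\le1+3|X|$ on the whole surface. Reflect $p$ across the bottom if $Q<\infty$. The maximum principle, applied to $\log|p|$ and to $-3\log|p|-\log|1+s|$, gives $|p|\le1$ and the first bound in (\ref{bounds}).

Let $X\le1/\varepsilon$ and $k=\pi/X$. Apply Green's formula in the square $(0,X)^2$ to $\Theta$ and $\sin(ks_2)\sinh(k(X-s_1))$. On the side $s_1=0$ the outer normal derivative of $\Theta$ is $\tau'$, by the Cauchy--Riemann equations. On the other sides the test function vanishes and has nonpositive outer derivative. Therefore
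$$k\coth\pi\int_0^X\Theta\sin ks_2\,ds_2\ge\int_0^Xe^{-3\tau}\sin\Theta\,\sin ks_2\,ds_2\ge\frac2\pi e^{-3\tau(X)}\int_0^X\Theta\sin ks_2\,ds_2 .$$
So $e^{3\tau(X)}\ge2\pi^{-2}X\tanh\pi\ge X/5$.

Finally, $G(s)=F(-s)$ solves $G'=-1/(p(F+G))$, and $F+G=e^{2\tau}\ge1$ on the imaginary axis. The functions $F$, $p$, $1/p$ are uniformly bounded on bounded parts of the fluid region. Integration along horizontal segments therefore continues $G$, with uniform bounds, a fixed distance to the right of any bounded part of the axis. Montel's theorem completes the proof.
\end{proof}

\section{Properties of $F$ on the first sheet}

The main result of this section is the following representation. It is the analog, for crest solutions, of the first sheet results in \cite{Tan,PT}. The bound $\vartheta\le\pi/2$ is essential in \S4.

\begin{Proposition}\label{sheet}
For a crest solution there is $v>0$ such that $p$ extends to $\mathbb C\setminus(-\infty,-v]$ and
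\begin{equation}\label{rep}
\log p(s)=\frac1\pi\int_v^\infty\vartheta(t)\Big(\frac1{t+s}-\frac1t\Big)dt,\qquad 0<\vartheta\le\frac\pi2 .
\end{equation}
\end{Proposition}

The proof uses $D=F+G$, where $G(s)=F(-s)$. By (\ref{main}),
\begin{equation}\label{abel}
D'=p-\frac1{pD},\qquad p(-s)=\frac1{p(s)D(s)},\qquad D(iX)>0 .
\end{equation}

\begin{Lemma}\label{quad}
Let $L\le\infty$, and suppose that $-\pi/2\le\arg p<0$ for $\Re s\ge0$, $0<\Im s<L$. Then $D$ extends holomorphically to this region. For $\Re s>0$ it satisfies $-\pi/2<\arg D<0$, and $\Im D$ decreases along horizontal lines.
\end{Lemma}

\begin{proof}
Integrate (\ref{abel}) to the right from the imaginary axis. As long as $-\pi/2<\arg D\le0$, we have $\arg(1/(pD))\in(0,\pi)$, and so $\Im D'<0$. Thus $D$ moves away from the real axis and from $0$. At a point where $D=-id$ with $d>0$ we would have
$$\Re D'=\Re p-\frac{\Im p}{d|p|^2}>0,$$
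so $D$ cannot reach the imaginary axis. Since $D'$ stays locally bounded, the solution exists on the whole ray. It depends holomorphically on $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sheet}]
By (\ref{bounds}), $p$ is not constant, so $\Theta>0$ in the open first quadrant. Also $\Theta(X)>0$ for $X>0$: at a zero the normal derivative $e^{-3\tau}\sin\Theta$ would vanish, contrary to Hopf's lemma. By Lemma \ref{quad}, (\ref{abel}) and symmetry, $p$ extends to the upper half-plane with $-\pi<\arg p<0$. Hopf's lemma then gives $p'<0$ on $[0,\infty)$.

On the positive axis, $m=p^2D$ satisfies
$$m(0)=1,\qquad m'=2mp'/p+p^3(1-1/m).$$
Thus $m$ decreases strictly while it is positive. Now $D'=p(1-1/m)$, and $\int_0^\infty p=\infty$ by (\ref{bounds}). It follows that $D$ reaches $0$ at a finite point $v$.

By Lemma \ref{ode} of the Appendix, $D^2\sim-2(s-v)/p(v)$ near $v$. The boundary values of $D$ from above therefore have $\Im D<0$ just to the right of $v$. On the real axis $\Im D'=\Im D/(p|D|^2)$, so these boundary values continue regularly along $(v,\infty)$ with $\Im D<0$. By Lemma \ref{quad} they have $\Re D\ge0$.

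Put $\vartheta(t)=-\arg D(t+i0)\in(0,\pi/2]$. By (\ref{abel}), the bounded harmonic function $\arg p$ in the upper half-plane has boundary values $0$ on $(-v,\infty)$ and $-\vartheta(t)$ at $-t<-v$. Poisson's formula and $p(0)=1$ give (\ref{rep}).
\end{proof}

Set $\vartheta=0$ on $(0,v)$ and $\sigma(X)=3X\tau'(X)$. A dot denotes $X\,d/dX$. From (\ref{rep}),
\begin{equation}\label{kernels}
\Theta(X)=\frac1\pi\int_0^\infty\frac{X\vartheta(t)\,dt}{t^2+X^2},\qquad
\sigma(X)=\frac3\pi\int_0^\infty\frac{2tX^2\vartheta(t)\,dt}{(t^2+X^2)^2}.
\end{equation}

\begin{Corollary}\label{ineq}
For $X>0$ we have $0<\Theta\le\pi/4$, $0<\sigma\le3/2$ and $\dot\Theta\ge-\min(\Theta,1/4)$.
\end{Corollary}

\begin{proof}
The first two bounds follow from $\vartheta\le\pi/2$. The kernel of $\dot\Theta$ is $X(t^2-X^2)/(t^2+X^2)^2$. Its modulus is at most the kernel of $\Theta$, and its negative part has integral $1/2$.
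\end{proof}

\section{Asymptotics of a crest solution for large $s$}

From now on $\zeta=x+iy$. Let $p_0(s)=(3s/2)^{-1/3}$ be the derivative of the corner flow, and put
$$\omega(\zeta)=\log\frac{p(e^\zeta)}{p_0(e^\zeta)},\qquad |y|<\pi .$$
This section establishes the following.

\begin{Proposition}\label{far}
As $x\to+\infty$, uniformly for $|y|\le\pi/2$,
\begin{equation}\label{exp}
\omega(\zeta)=ae^{\lambda\zeta}+\bar ae^{\bar\lambda\zeta}+O(e^{-3x/2}),
\end{equation}
where the constant $a$ is not zero.
\end{Proposition}

The proof is given after two lemmas. The first uses the uniqueness theorem of Amick, Fraenkel and Toland \cite{AFT}: \emph{the only solution of
\begin{equation}\label{aft}
\theta(X)=\frac1{3\pi}\int_0^\infty\log\Big|\frac{X+Y}{X-Y}\Big|\,\frac{\sin\theta(Y)}{\int_0^Y\sin\theta}\,dY,\qquad X>0,
\end{equation}
with $\inf\theta>0$ and $\sup\theta\le\pi/3$ is $\theta\equiv\pi/6$.}

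\begin{Lemma}\label{conv}
As $x\to+\infty$, $\omega\to0$ uniformly in each closed substrip of $|y|<\pi$.
\end{Lemma}

\begin{proof}
Let $r\to\infty$ along a sequence for which $\vartheta(r\,\cdot)$ converges weak-$*$ in $L^\infty$. Then $\Theta(r\,\cdot)\to\theta$ and $\sigma(r\,\cdot)\to\sigma_\infty$, where the limits again have the form (\ref{kernels}). By (\ref{tau}) and (\ref{bounds}),
$$r^{-1}e^{3\tau(rX)}\to3\int_0^X\sin\theta\ge\frac X5,\qquad \frac{\sigma_\infty(X)}X=\frac{\sin\theta(X)}{\int_0^X\sin\theta}.$$
The kernels in (\ref{kernels}) are related by the Hilbert transform identity
$$\frac1\pi\int_0^\infty\log\Big|\frac{X+Y}{X-Y}\Big|\frac{2tY\,dY}{(t^2+Y^2)^2}=\frac X{t^2+X^2}.$$
Hence $\theta$ solves (\ref{aft}). Moreover $\theta\le\pi/4$, and $X\theta(X)$ is increasing by (\ref{kernels}). Splitting the integral at $X/20$, we get
$$\frac X{15}\le\int_0^X\theta\le\frac{\pi X}{80}+X\theta(X)\log20 .$$
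So $\inf\theta>0$, and therefore $\theta\equiv\pi/6$.

It follows that $r^{1/3}p(rs)\to p_0(s)$ on the imaginary axis. The logarithms of these functions have bounded imaginary parts in $\mathbb C\setminus(-\infty,0]$, so the convergence is locally uniform there. The limit does not depend on the sequence.
\end{proof}

\begin{Lemma}\label{mellin}
The expansion (\ref{exp}) holds for some $a\in\mathbb C$. If $a=0$, then $\omega'=O(e^{-9x/4})$ for $|y|\le\pi/2$.
\end{Lemma}

\begin{proof}
Write $\omega(x+i\pi/2)=-T(x)-i\varphi(x)$, so that $\varphi=\Theta-\pi/6$. Equation (\ref{tau}) reads $1+3T'=2e^{-3T}\sin(\pi/6+\varphi)$. By Lemma \ref{conv}, for large $x$,
\begin{equation}\label{semi}
\mathcal L\omega:=-T'-T+\varphi/\sqrt3=O(T^2+\varphi^2).
\end{equation}
We regard $\mathcal L$ as a linear operator acting on the values of $\omega$ at $x\pm i\pi/2$. Then
$$\mathcal Le^{\nu\zeta}=\chi(\nu)e^{\nu x},\qquad \chi(\nu)=(\nu+1)\cos\frac{\pi\nu}2-\frac1{\sqrt3}\sin\frac{\pi\nu}2 .$$

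With $m=\nu+1$ we have $\chi=m\sin(\pi m/2)+3^{-1/2}\cos(\pi m/2)$. At a zero, $m^2$ is an eigenvalue of the self-adjoint problem
$$-Z''=m^2Z,\qquad Z'(0)=0,\qquad \sqrt3\,Z'(\pi/2)=Z(\pi/2),$$
and so is real. The imaginary zeros are $m=\pm i\mu$, and they are simple. For real $m$ with $|m|\le3/2$ we have $\chi>0$. Thus the only zeros of $\chi$ in $-5/2\le\Re\nu\le1/2$ are $\lambda$ and $\bar\lambda$. In this strip, away from the zeros,
\begin{equation}\label{mult}
e^{i\nu y}/\chi(\nu)=O\big((1+|\nu|)^{-1}\big)\qquad\text{uniformly for }|y|\le\pi/2 .
\end{equation}

Let $\Psi(\zeta)=\pi^{-1/2}\int_{-\infty}^\zeta e^{-t^2}dt$, and put $h=\mathcal L(\Psi\omega)$ and $g(x)=|(\Psi\omega)(x+i\pi/2)|$. As $x\to-\infty$, both $\omega$ and $\omega'$ are $O(|x|)$. Hence (\ref{semi}) gives
\begin{equation}\label{h}
|h|\le Cg^2+Ce^{-x^2/2}\qquad\text{on }\mathbb R .
\end{equation}
Let $\hat h(\nu)=\int_{\mathbb R}he^{-\nu x}dx$. Taking two-sided Laplace transforms, we obtain
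\begin{equation}\label{inv}
\Psi(\zeta)\omega(\zeta)=\frac1{2\pi i}\int_{\Re\nu=1/4}e^{\nu\zeta}\frac{\hat h(\nu)}{\chi(\nu)}\,d\nu,\qquad|y|\le\frac\pi2 .
\end{equation}

On $y=\pi/2$ the right side of (\ref{inv}) is a convolution $k*h$. By (\ref{mult}) and Plancherel's theorem, $e^{\pm x/2}k\in L^2$, so $e^{|x|/4}k\in L^1$. Since $g\to0$ at $+\infty$, (\ref{h}) implies for every $\kappa>0$ that
$$g\le|k|*(\kappa g+C_\kappa e^{-x^2/2}).$$
The weights $\rho_n=\min(e^{x/4},n)$ satisfy $\rho_n(x)\le e^{|x-x'|/4}\rho_n(x')$. For small $\kappa$ we deduce $\sup\rho_ng\le\frac12\sup\rho_ng+C$, with $C$ independent of $n$. Thus $g=O(e^{-x/4})$.

Suppose now that $g=O(e^{-\gamma x})$. By (\ref{h}), $\hat h$ is holomorphic for $\Re\nu>-2\gamma$ and square integrable on vertical lines. We can move the contour in (\ref{inv}) to $\Re\nu=-\gamma'$, for any $\gamma'<2\gamma$ with $\gamma'\le5/2$ and $\gamma'\ne1$. By (\ref{mult}) and the Cauchy--Schwarz inequality, the new integral is $O(e^{-\gamma'x})$ uniformly for $|y|\le\pi/2$.

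Take $\gamma'=0.45$, $0.8$, $3/2$ in turn. In the last step the poles $\lambda,\bar\lambda$ are crossed, and (\ref{exp}) follows. If $a=0$, one more step gives $\omega=O(e^{-5x/2})$. All derivatives of $\omega$ are bounded for $x\ge0$, $|y|\le\pi/2$, by Lemma \ref{conv}. Interpolation between $\omega$ and $\omega^{(10)}$ then gives $\omega'=O(e^{-9x/4})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{far}]
Assume $a=0$. The function
$$E(s)=\omega'(\log s)=sp'/p+1/3$$
is holomorphic for $\Re s\ge0$ and is $O(|s|^{-9/4})$ there. By Cauchy's theorem, $\int_{i\mathbb R}s^3E^2ds=0$. Since $E(iX)=(1-\sigma)/3-i\dot\Theta$, the imaginary part of this identity is
\begin{equation}\label{poh}
\int_0^\infty X^3(1-\sigma)\dot\Theta\,dX=0 .
\end{equation}

By (\ref{tau}), $\sigma=3Xe^{-3\tau}\sin\Theta$, so that $\dot\sigma/\sigma=1-\sigma+\dot\Theta\cot\Theta$. With $\Phi=\sigma-1-\log\sigma$, this gives
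$$(1-\sigma)\dot\Theta=-\tan\Theta\,\big(\dot\Phi+(1-\sigma)^2\big).$$
Insert this in (\ref{poh}) and integrate by parts. The boundary terms vanish, because $\Phi=O(|\log X|)$ at $0$ and $\Phi=O(X^{-9/2})$ at $\infty$. We find
\begin{equation}\label{poh2}
\int_0^\infty X^3\tan\Theta\,\Big[\Big(4+\frac{2\dot\Theta}{\sin2\Theta}\Big)\Phi-(1-\sigma)^2\Big]dX=0 .
\end{equation}

By Corollary \ref{ineq},
$$\frac{2\dot\Theta}{\sin2\Theta}\ge-\frac{1/2}{\sin(1/2)}>-1.05,\qquad
\frac{\Phi}{(1-\sigma)^2}=\int_0^1\frac{t\,dt}{1+t(\sigma-1)}\ge2-4\log\frac32>\frac38 .$$
As $2.95\cdot3/8>1.1$, the bracket in (\ref{poh2}) is at least $(1-\sigma)^2/10$. Hence $\sigma\equiv1$, which is impossible since $\sigma(0)=0$.
\end{proof}

\section{Estimates on the higher sheets and singularities of the leading order equation}

Let $f_0(\zeta)=(3/2)^{2/3}e^{2\zeta/3}$, and write
$$f=f_0(1+u),\qquad w=u+\tfrac32u'=e^\omega-1 .$$
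A subscript $-$ denotes evaluation at $\zeta-i\pi$. With $\alpha=e^{i\pi/3}$, equation (\ref{shift}) becomes the autonomous equation
\begin{equation}\label{auto}
(1+w)(1+w_-)(1+\alpha u+\bar\alpha u_-)=1 .
\end{equation}
We introduce
$$\xi=e^{\lambda\zeta},\qquad |\xi|=e^{-x+\mu y},\qquad \xi_-=-e^{-\pi\mu}\xi,\qquad
\mathcal D_\delta=\{\zeta:\ y\ge-\pi/2,\ |\xi|<\delta\}.$$
Note that $\xi$ has period $P$. Let $b=a/(1+3\lambda/2)$, so that $b\ne0$.

\begin{Proposition}\label{trans}
For small $\delta>0$, $u$ extends holomorphically to $\mathcal D_\delta$. As $n\to\infty$,
$$u(\zeta+nP)\to U(\xi)$$
locally uniformly in the half-plane $|\xi|<\delta$. The limit $U$ is holomorphic at $\xi=0$, solves (\ref{auto}), and satisfies $U=b\xi+O(\xi^2)$.
\end{Proposition}

\begin{proof}
Put $u^0=be^{\lambda\zeta}+\bar be^{\bar\lambda\zeta}$. Since $\chi(\lambda)=\chi(\bar\lambda)=0$, this function solves the linearization of (\ref{auto}), namely $w+w_-+\alpha u+\bar\alpha u_-=0$. Also $u^0=O(\xi)$ for $y\ge-\pi/2$.

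Integrating $u+\frac32u'=e^\omega-1$ and using (\ref{exp}), we get
$$u=u^0+c_0e^{-2\zeta/3}+O(e^{-3x/2})\qquad\text{for }|y|\le\pi/2 .$$
On $y=\pi/2$, equation (\ref{auto}) gives $2\alpha c_0e^{-2\zeta/3}=O(e^{-x})$, so $c_0=0$. Set
$$d=u-u^0,\qquad d_1=d+\tfrac32d',\qquad \|d\|=\sup\frac{|d|+|d_1|}{|\xi|^{3/2}} .$$
For some $K\ge1$ we thus have $\|d\|\le K$ on the set $|y|\le\pi/2$, $|\xi|<1$.

Solving (\ref{auto}) for $w$, we obtain
$$d_1+\alpha d=\mathcal R:=-(d_1)_--\bar\alpha d_-+\mathcal N(u,u_-,w_-),$$
where $\mathcal N$ is holomorphic near $0$ and vanishes there to second order. Equivalently, $d'+\beta d=\frac23\mathcal R$ with $\beta=1+i/\sqrt3$. For functions that are $O(e^{-3x/2})$ along horizontal lines, this is the same as
\begin{equation}\label{fix}
d(\zeta)=-\frac23\int_0^\infty e^{\beta t}\mathcal R(\zeta+t)\,dt,\qquad d_1=\mathcal R-\alpha d .
\end{equation}

If $|\mathcal R|\le M|\xi|^{3/2}$, then (\ref{fix}) gives $|d|\le\frac43M|\xi|^{3/2}$ and $\|d\|\le\frac{11}3M$. The shift supplies a small factor: since $\mu>1/\sqrt3$,
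$$|\xi_-|^{3/2}=e^{-3\pi\mu/2}|\xi|^{3/2}\le|\xi|^{3/2}/15 .$$
Take $\delta<K^{-2}$. On the ball $\|d\|\le K$ the arguments of $\mathcal N$ are then $O(\xi)$. Hence $|\mathcal N|\le C\delta^{1/2}|\xi|^{3/2}$, and $\mathcal N$ has Lipschitz constant $C\delta$.

Let $S_j=\{|y-j\pi|\le\pi/2,\ |\xi|<\delta\}$, and suppose that $d$ is known on $S_{j-1}$ with $\|d\|\le K$. For small $\delta$, independent of $j$,
$$\tfrac{11}3\big(K/15+C\delta^{1/2}\big)\le K .$$
So (\ref{fix}) is a contraction of the ball $\|d\|\le K$, in the space where $d$ and $d_1$ are continuous on $S_j$ and holomorphic inside. The contraction argument also applies on each horizontal half-line separately. By uniqueness, the fixed point agrees with the previous function on the common edge of $S_{j-1}$ and $S_j$. Induction and Morera's theorem extend $u$ to $\mathcal D_\delta$, with $\|d\|\le K$.

The translates $u(\zeta+nP)$ form a normal family in the half-plane $|\xi|<\delta$, and $e^{\bar\lambda(\zeta+nP)}\to0$. Every limit $U$ therefore solves (\ref{auto}) there, with $\|U-b\xi\|\le K$. For two such solutions, (\ref{fix}) gives
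$$\|U_1-U_2\|\le\tfrac{11}3\big(\tfrac1{15}+C\delta\big)\|U_1-U_2\|,$$
so they coincide. Hence the whole sequence converges, and $U$ has period $P$. Thus $U$ is a holomorphic function of $\xi$ for $0<|\xi|<\delta$, and $U=b\xi+O(|\xi|^{3/2})$. The singularity at $\xi=0$ is removable.
\end{proof}

\begin{Lemma}\label{picard}
The Taylor series of $U$ at $\xi=0$ has a finite radius of convergence $\rho$.
\end{Lemma}

\begin{proof}
Suppose that $U$ is entire. Then $f_\infty=f_0(1+U(e^{\lambda\zeta}))$ is an entire solution of (\ref{shift}). By (\ref{auto}), the entire function
$$V(\xi)=1+U+\tfrac32\lambda\xi\,U'(\xi)$$
has no zeros. Also $V(0)=1$ and $V'(0)=a\ne0$.

Put $g(\zeta)=f_\infty(\zeta-i\pi)$. Writing (\ref{shift}) at $\zeta$ and at $\zeta-i\pi$, we see that $f_\infty(\zeta)$ and $f_\infty(\zeta-2\pi i)$ solve the same first order equation
$$Z'=-\frac{e^{2\zeta}}{g'\,(Z+g)},$$
and that its denominator never vanishes along either of them. Consequently
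$$W:=e^{-4\pi i/3}\,\frac{V(e^{-2\pi\mu}\xi)}{V(\xi)}=\frac{f_\infty'(\zeta-2\pi i)}{f_\infty'(\zeta)}=\frac{f_\infty(\zeta)+g(\zeta)}{f_\infty(\zeta-2\pi i)+g(\zeta)} .$$
If $W=1$ at some point, the two solutions meet there. They then coincide, and $W\equiv1$. This contradicts $W(0)=e^{-4\pi i/3}$.

So $W$ is an entire function of $\xi$ omitting $0$ and $1$, and by Picard's theorem it is constant. But $W'(0)=e^{-4\pi i/3}(e^{-2\pi\mu}-1)a\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Let $e^{\lambda\zeta_*}$ be a singular point of $U$ on $|\xi|=\rho$. The function $f_\infty$ solves (\ref{shift}) in the half-plane $|\xi|<\rho$, which contains the vertical ray below $\zeta_*$. In this half-plane $f_\infty'\ne0$, by (\ref{shift}). In particular, $g=f_\infty(\cdot-i\pi)$ is holomorphic at $\zeta_*$ with $g'\ne0$. The sum $D=f_\infty+g$ satisfies
\begin{equation}\label{Dz}
D'=g'-\frac{e^{2\zeta}}{g'D}
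\end{equation}
and is singular at $\zeta_*$. By Lemma \ref{ode}(a), $D\to0$ as $\zeta\to\zeta_*$ along the ray.

The functions $e^{-2nP/3}f(\zeta+nP)$ solve (\ref{shift}), and they converge to $f_\infty$ for $|\xi|<\delta$ by Proposition \ref{trans}. Corollary \ref{persist} of the Appendix gives them branch points $\zeta_*+o(1)$, reached vertically from the region $|\xi|<\delta$. Translate back by $nP$. The remaining part of the vertical segment, down to the real axis, lies in $\mathcal D_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that the theorem fails for some $N$ and $\eta$. Then there are waves $F_k$ with $\varepsilon<1/k$ for which the conclusion fails with $R=k$. Scale them so that $q=1$. By Proposition \ref{compact}, we may assume that they converge to a crest solution $F$.

By Lemma \ref{key}, choose $N$ consecutive branch points $\zeta_n$ of $F(e^\zeta)$ whose differences are within $\eta/2$ of $P$. Near each segment $x=\Re\zeta_n$, $|y|\le\pi/2$, we have $F_k(e^\zeta)\to F(e^\zeta)$. By Corollary \ref{persist}, $F_k(e^\zeta)$ has branch points converging to these $\zeta_n$, reached along vertical segments, and its values at them converge. So (a)--(c) hold for large $k$ with a fixed $R$, a contradiction.
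\end{proof}

\section{Waves of arbitrary height on deep water}

In this section we prove Theorem \ref{T2}. Since $p$ is bounded and periodic,
$$p=1/c+O(e^{-\pi\Re s/L}),\qquad F(s)=s/c+O(1),\qquad F(s+2iL)=F(s)+2iL/c .$$
By the maximum principle, the hypothesis of Lemma \ref{quad} holds. So $G(s)=F(-s)$ and $D=F+G$ extend to $\Re s\ge0$, $0<\Im s<L$.

\begin{Lemma}\label{deep}
Let $\Im s_0=L/2$, with $\Re s_0$ large. Then $G$ continues from $s_0$ to the half-plane $\Re s\ge\Re s_0$, where
$$G=-c^2\log s+O(1),\qquad G'=O(1/s).$$
Moreover, $G'\sim-c^2/s$ as $\Re s\to\infty$.
\end{Lemma}

\begin{proof}
On the line $\Im s=L/2$ we have $\Re D>0$, the quantity $|\Im D|$ increases, and
$$-\Im D'=c\,|\Im D|/|D|^2+o(1).$$
Hence $D$ is unbounded. Once $|D|$ and $\Re s$ are large, $D'$ is close to $1/c$, and $|D|$ stays large because $\Re D>0$. Thus $D\sim s/c$ on this line.

Now integrate (\ref{abel}) along segments from $s_0$ into the half-plane. The inequality $|D-s/c|\le|s|/(2c)$ persists, since it keeps $D'$ close to $1/c$. It follows that $G'=-1/(pD)=O(1/s)$. Then $D=s/c+O(\log|s|)$, and
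$$G'=-\frac{c^2}s-\frac cs\Big(\frac1p-c\Big)+O\Big(\frac{\log|s|}{|s|^2}\Big).$$
The function $1/p-c$ has a bounded primitive, so an integration by parts finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Choice of the sheet.} By periodicity,
$$B_k(s)=G(s+2iLk)+2iLk/c$$
is a branch of $F(-s)$ near $s_0$, and $F'B_k'(F+B_k)=-1$. On the segment $[-s_0,s_0]$ the first sheet of $F$ is holomorphic, with $F'\ne0$. Since $|B_k(s_0)|$ is of order $k$, we can continue $B_k$ along this segment, and it changes by $O(1/k)$.

Thus $H_k(t)=B_k(-t)$ is a branch of $F(t)$ near $t=s_0$. The sum $Y=G+H_k$ solves
\begin{equation}\label{Y}
Y'=G'-\frac1{G'Y},\qquad Y(s_0)=\frac{iM}c,
\end{equation}
with $M=M_k$. By Lemma \ref{deep},
\begin{equation}\label{Mk}
M_k=2Lk+ic^3\log k+O(1),\qquad M_{k+1}-M_k\to2L .
\end{equation}

\emph{Existence of the branch point.} Consider (\ref{Y}) for all large $M$ with $|\arg M|<1/10$. We integrate along segments from $s_0$, of length at most $2|M|$, in the sector $|\arg t|\le\pi/4$. The function $D$ solves the same differential equation as $Y$. Hence, as long as $Y\ne0$,
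\begin{equation}\label{YY}
Y(t)^2=D(t)^2-D(s_0)^2-\frac{M^2}{c^2}+2\int_{s_0}^tG'\,(Y-D).
\end{equation}
This gives first $Y=O(M)$, and then
$$c^2Y^2=t^2-M^2+O(|M|\log|t|).$$
In the variable $r=t/M$, the function $Z=cY/M$ therefore converges to $(r^2-1)^{1/2}$ near each point of $(0,1)$. Near $r=1$, the coefficients of its equation converge to those of $dZ/dr=r/Z$. By Lemma \ref{ode}(b), $Y$ has a square-root branch point $t(M)=M(1+o(1))$, which is holomorphic in $M$.

\emph{Location.} The formula for $Y^2$ gives
$$Y-iM/c=O(|t|^2/|M|+\log|t|)$$
for $|t|\le|M|/2$. For larger $t$ the same bound follows from $Y=O(M)$. Hence $\int G'(Y-iM/c)$ and $\int G'D$ are both $O(M)$. At $t=t(M)$, where $Y=0$, (\ref{YY}) yields
$$D^2=M^2/c^2+2icM\log M+O(M),\qquad\text{so}\qquad D=M/c+ic^2\log M+O(1).$$
Since $D=t/c-c^2\log t+O(1)$, we conclude that
$$t(M)=M+c^3(1+i)\log M+O(1).$$
By Cauchy's estimate, $t'(M)\to1$ in any smaller sector. In view of (\ref{Mk}), the points $t_k=t(M_k)$ have the stated asymptotics. They are square-root branch points of $H_k=Y-G$.

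Finally, $\Re t_k\to\infty$, while $\Im t_k\to\infty$ with increments tending to $0$. This gives the last assertion.
\end{proof}

\section{Appendix: Branch points of a nonlinear ODE}

We collect here the elementary local facts used above. They concern the equation
\begin{equation}\label{local}
Z'=A(t)+\frac{B(t)}Z,
\end{equation}
where $A$ and $B$ are holomorphic near $t_*$ and $B(t_*)\ne0$.

\begin{Lemma}\label{ode}
Let $Z$ be a nonvanishing solution of (\ref{local}) along a segment $[t_0,t_*)$.
\begin{enumerate}
\item[(a)] Either $Z$ continues holomorphically to $t_*$, or $Z\to0$. In the second case $t_*$ is a square-root branch point, and $Z^2\sim2B(t_*)(t-t_*)$.
\item[(b)] Suppose that $Z\to0$. Let $A_k\to A$ and $B_k\to B$ uniformly near $t_*$, and let solutions $Z_k$ of the perturbed equations converge to $Z$ near each point of $[t_0,t_*)$. Then, for large $k$, $Z_k$ vanishes at a square-root branch point $t_k\to t_*$. It has no other singularity in a fixed disc about $t_*$. If the data depend holomorphically on a parameter, so does $t_k$.
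\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Since $|(Z^2)'|\le C(1+|Z|)$, the function $Z^2$ has a finite limit at $t_*$. If the limit is not zero, then $Z$ has a nonzero limit, at which (\ref{local}) is regular. If it is zero, use
$$\frac{dt}{dZ}=\frac Z{B+AZ},$$
which is regular at $(Z,t)=(0,t_*)$. The graph of our solution tends to this point, so it lies on the integral curve through it,
$$t=T(Z)=t_*+\frac{Z^2}{2B(t_*)}+O(Z^3).$$

(b) Fix $t_1$ on the segment, close to $t_*$. The integral curves $t=T_k(Z)$ of the perturbed equations through $(Z_k(t_1),t_1)$ converge to $T$ on a fixed disc about $Z=0$. Also $T_k'(0)=0$. By Rouch\'e's theorem, $T_k$ covers a fixed disc about $t_*$ twice, with the single critical value $t_k=T_k(0)$. The last assertion follows from the holomorphic dependence of $T_k$ on the data.
\end{proof}

\begin{Corollary}\label{persist}
Let $f_k\to f$ uniformly near a segment $[\zeta_0-i\pi,\zeta_0]$ on which $f'\ne0$, and let these functions satisfy (\ref{shift}) near $\zeta_0$. Suppose that $f$ continues upward along a vertical segment $[\zeta_0,\zeta_*)$, and that $f(\zeta)+f(\zeta-i\pi)\to0$ as $\zeta\to\zeta_*$.

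Then, for large $k$, $f_k$ has a square-root branch point $\zeta_k\to\zeta_*$, reached along the vertical line through $\zeta_k$. At this point $f_k(\zeta_k)+f_k(\zeta_k-i\pi)=0$, and $f_k(\zeta_k)\to f(\zeta_*)$.
\end{Corollary}

\begin{proof}
Equation (\ref{shift}) persists along $[\zeta_0,\zeta_*)$, so $f'$ and $D=f+f(\cdot-i\pi)$ do not vanish there. On each segment of length at most $\pi$, (\ref{Dz}) is an ordinary differential equation whose coefficient $g=f(\cdot-i\pi)$ is known from the previous segment. By continuous dependence, applied finitely many times, $f_k\to f$ near every compact part of $[\zeta_0,\zeta_*)$. In particular, $f_k(\cdot-i\pi)\to g$ near $\zeta_*$, and $g'(\zeta_*)\ne0$. Now apply Lemma \ref{ode}(b) to (\ref{Dz}).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFT} C. J. Amick, L. E. Fraenkel and J. F. Toland, On the Stokes conjecture for the wave of extreme form, Acta Math. 148 (1982), 193--214.
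\bibitem{AT1} C. J. Amick and J. F. Toland, On solitary water-waves of finite amplitude, Arch. Rational Mech. Anal. 76 (1981), 9--95.
\bibitem{AT2} C. J. Amick and J. F. Toland, On periodic water-waves and their convergence to solitary waves in the long-wave limit, Philos. Trans. Roy. Soc. London A 303 (1981), 633--669.
\bibitem{BDS} E. Byrnes, B. Deconinck and A. Semenova, Stokes waves in water of finite depth, arXiv:2506.03436.
\bibitem{CC} O. Costin and R. D. Costin, On the formation of singularities of solutions of nonlinear differential systems in antistokes directions, Invent. Math. 145 (2001), 425--485.
\bibitem{CT} O. Costin and S. Tanveer, Complex singularity analysis for a nonlinear PDE, Comm. Partial Differential Equations 31 (2006), 593--637.
\bibitem{CrT} S. C. Crew and P. H. Trinh, New singularities for Stokes waves, J. Fluid Mech. 798 (2016), 256--283.
\bibitem{Grant} M. A. Grant, The singularity at the crest of a finite amplitude progressive Stokes wave, J. Fluid Mech. 59 (1973), 257--262.
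\bibitem{KN} G. Keady and J. Norbury, On the existence theory for irrotational water waves, Math. Proc. Cambridge Philos. Soc. 83 (1978), 137--157.
\bibitem{LF} M. S. Longuet-Higgins and M. J. H. Fox, Theory of the almost-highest wave: the inner solution, J. Fluid Mech. 80 (1977), 721--741.
\bibitem{Lush} P. M. Lushnikov, Structure and location of branch point singularities for Stokes waves on deep water, J. Fluid Mech. 800 (2016), 557--594.
\bibitem{McL} J. B. McLeod, The Stokes and Krasovskii conjectures for the wave of greatest height, Stud. Appl. Math. 98 (1997), 311--333.
\bibitem{PT} P. I. Plotnikov and J. F. Toland, The Fourier coefficients of Stokes' waves, in: Nonlinear Problems in Mathematical Physics and Related Topics I, Kluwer/Plenum, 2002, 303--315.
\bibitem{Tan} S. Tanveer, Singularities in water waves and Rayleigh--Taylor instability, Proc. Roy. Soc. London A 435 (1991), 137--158.
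\end{thebibliography}

\end{document}
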